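# Exponential Backoff on a Crowded Channel: The Throughput Threshold Is One Half

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the loads that binary exponential backoff can carry when a large number $N$ of buffered stations share a collision channel. The protocol was known to be unstable for large $N$ when the total arrival rate $\lambda$ exceeds $1/2$, and to be stable when $\lambda=O(N^{-3/4-\delta})$. We prove that its long-run throughput tends to $\lambda$ as $N\to\infty$ if and only if $\lambda\le 1/2$. Throughout this range, the limiting fractions of idle, successful and collision slots are $1/2$, $\lambda$ and $1/2-\lambda$. This contrasts with the infinite-population model, whose throughput is zero at every arrival rate. The result concerns throughput and does not assert positive recurrence for fixed $N$.

## I. Introduction

### A. Background

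Binary exponential backoff is the retransmission rule of Ethernet [1]. In its standard slotted form, a packet that has suffered $b$ collisions is sent with probability $2^{-b}$. The rule does not use the number of stations, and it is meant to keep working when that number is large. The basic question is whether it then carries a non-vanishing amount of traffic, and up to which load.

### B. Taxonomy and Motivations

Three models of the protocol have been studied.

In the *infinite-population* model [2], packets arrive as a Poisson stream and each contends on its own. Aldous [3] proved that the throughput is zero for every positive arrival rate. Goldberg and Lapinskas [4] recently proved that no backoff rule is positive recurrent in this model.

In the *saturated* model, $N$ stations always have a packet to send. It is usually analyzed under a decoupling approximation [5], which predicts a limiting throughput of $(\ln 2)/2\approx 0.347$ [6]. Combes, Mathieu and Bonald [7] showed that the exact dynamics can depart from this approximation, with stations excluded for long periods.

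This paper is about the *buffered* model, in which each of $N$ stations queues its own arrivals. Goodman, Greenberg, Madras and March [8] proved positive recurrence for total rates up to $N^{-C\log N}$. Al-Ammal, Goldberg and MacKenzie [9] improved this to order $N^{-3/4-\delta}$. Håstad, Leighton and Rogoff [10] proved instability for $\lambda>1/2$ and $N$ large, and Shenker [11] studied the model by approximations and simulation. The question of the exact threshold is raised again in [4]. We know of no earlier positive lower bound on the throughput of this model that is uniform in $N$, at any fixed arrival rate.

### C. Contributions

Let $\theta_N(\lambda)$ be the long-run throughput of $N$ buffered stations with equal arrival rates $\lambda/N$, where $0<\lambda<1$. Theorems 1 and 2 give
$$\lim_{N\to\infty}\theta_N(\lambda)=\lambda\quad\Longleftrightarrow\quad\lambda\le\tfrac12 .$$
This settles the threshold question for throughput in the many-station limit. The new direction is Theorem 1, which covers $\lambda\le1/2$. Theorem 2 is a version of the instability result of [10], included for completeness. The threshold for positive recurrence is not determined here.

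#### 1) Mathematical Approach

A station with a long queue can capture the channel and empty its queue in one block, isolated from the other stations. We use these blocks to classify the stationary regimes of a compactified chain, and to express the backlog through the times since the stations' counters were last zero. As $N\to\infty$, this gives an integral equation for the excess of busy over idle slots. For $\lambda\le1/2$, its only solution is zero.

Several ingredients come from earlier work. The capture effect is well known [12]. The sum of the backoff windows is part of the potential function of [10]. Setting large coordinates to infinity is the idea behind induced chains [13]. The series in Section IV-B is of the kind found by Flajolet for approximate counting [14]. We also use Aldous's theorem, in the form stated in Section III-C.

#### 2) Implications for Random Access

The limits of many stations and of large time do not commute: Aldous's collapse is not the long-run behavior of large finite systems. It does leave a trace, since for large $N$ the channel is busy half of the time, however small the fixed load. The threshold $1/2$ also exceeds the value suggested by decoupling.

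### D. Paper Organization

Section II sets up the model. Section III studies it for fixed $N$. Section IV takes $N\to\infty$ and states the two theorems. Section V lists open questions. The appendix contains the proofs for Section IV.

## II. Description of the Dynamics

### A. Arrivals and Access Rule

Fix $\lambda\in(0,1)$ and $N\ge2$. At time $n$, the end of slot $n$, station $i$ has a queue length $Q_i(n)$ and a counter $b_i(n)$. All are zero at time $0$. Slot $n+1$ proceeds as follows, with independent random choices.

- Each station receives a packet with probability $\lambda/N$.
- Each non-empty station $i$ then sends with probability $2^{-b_i(n)}$.
- With no sender, the slot is *idle*. With one sender, it is a *success*: one packet leaves and the sender's counter is reset to $0$. Otherwise it is a *collision*, and each sender's counter increases by one.

The following consequence of the rules is used several times.

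**(F)** A station that is non-empty and has counter $0$ at the end of a slot has succeeded in that slot.

Let $Z(n)$ be the state, $Q=\sum_iQ_i$ the backlog, and $D(n)$ the number of successes up to time $n$. The throughput is
$$\theta_N(\lambda)=\liminf_{t\to\infty}\mathbb E D(t)/t .$$
Put $\xi_n=-1$ if slot $n$ is idle and $\xi_n=1$ otherwise, and let $S(n)=\xi_1+\dots+\xi_n$. The symbols $\mathbb E_n,\mathbb P_n$ denote conditioning on the past up to time $n$, and $\Delta$ denotes the increment from $n$ to $n+1$.

### B. Windows and Ages

Define the *window* and the *age* of station $i$ by
$$W_i=\max(2,2^{b_i}),\qquad A_i(n)=n-\max\{m\le n: b_i(m)=0\}.$$
Let $X(n)$ be the number of stations with counter $0$. Let $\sigma_i(n)$ be the conditional probability that $i$ succeeds in slot $n+1$, so that $\sum_i\sigma_i\le1$.

**Lemma 1.** *If $b_i(n)=0$, then $\Delta W_i=0$. If $b_i(n)\ge1$, then $\sigma_i=\mathbb P_n(\mathrm{idle})/(W_i-1)$ and, for every function $\varphi$,*
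$$\mathbb E_n\Delta\big(W_i\varphi(W_i)\big)=(1+\mathbb E_n\xi_{n+1})\varphi(2W_i)-\varphi(W_i)+2\sigma_i\big(\varphi(2)-\varphi(2W_i)\big).\tag{1}$$
*In particular, $\mathbb E_n\Delta W_i=\mathbf 1\{b_i\ge1\}\,\mathbb E_n\xi_{n+1}$. Moreover,*
$$\mathbb E_n|\Delta W_i|\le1,\qquad \mathbb EW_i(n)^2\le2(n+2)^2,\qquad \mathbb E\sum_{n<t}\Big(\frac{A_i(n)+1}{W_i(n)}\Big)^2\le16t.\tag{2}$$

*Proof.* Let $b_i\ge1$, and let $u$ be the probability that no other station sends. Then $\sigma_i=u/W_i$ and $\mathbb P_n(\mathrm{idle})=u-\sigma_i$. The drift equals $2(1-u)\varphi(2W_i)+2\sigma_i\varphi(2)-\varphi(W_i)$, which is (1).

The first bound in (2) is immediate, and the second follows from $\mathbb E_n\Delta W_i^2\le3W_i$. For the third, put $y=(A_i+1)/W_i$. If $b_i\ge1$, then
$$\mathbb E_n\Delta(A_i^2/W_i)\le2y-y^2/2\le4-y^2/4 .$$
The last bound also holds if $b_i=0$. Sum over $n<t$. ∎

Stations send independently given the past. Hence, for any set $\mathcal S$ of stations determined at time $n$,
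$$\mathbb E_n\Big(\sum_{i\in\mathcal S}W_i\mathbf 1\{i\text{ sends}\}\Big)^2\le2\sum_{i\in\mathcal S}W_i+4N^2.\tag{3}$$

## III. Captures and Stationary Regimes

### A. Compactification

Allow $Q_i$ and $b_i$ to take the value $\infty$, keeping the constraint that $b_i\ge1$ implies $Q_i\ge1$. An infinite queue stays infinite, and a station with an infinite counter never sends. The state space $\mathcal Z$ is then compact, and the transition kernel $P$ preserves continuity. Let $\Pi$ be the compact set of invariant laws. For $\pi\in\Pi$, we write $\pi(\cdot)$ for stationary expectations involving a state and the following slot.

**Lemma 2.** *(a) If continuous functions $g_k$ decrease to a bounded function $g$, then $\max_\Pi\pi(g_k)\downarrow\max_\Pi\pi(g)$.*

*(b) If $g$ is continuous and $\pi(g)\le0$ for all $\pi\in\Pi$, then a.s.*
$$\max_{0\le m\le n\le t}\ \sum_{m\le k<n}g(Z(k))=o(t).$$

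*Proof.* For (a), take a limit point of the maximizers. For (b), limit points of Cesàro averages of $P^k(z,\cdot)$ are invariant, even when $z$ varies. So for each $\eta>0$ there is an $\ell$ with $\ell^{-1}\sum_{k<\ell}P^kg\le\eta$ on $\mathcal Z$. Thus $g\le\eta+u-Pu$ for a bounded $u$. Apply the strong law for bounded martingale differences. ∎

### B. Capture Blocks

**Definition.** A *capture block* of station $i$ starts from a state with $b_i=0$ and $Q_i\ge1$. It is *broken* in the first slot that starts with $b_i=1$ and in which another station sends. It is *completed* if $Q_i$ reaches $0$ before that. A slot is *lost* for $i$ if it is not a success of $i$.

While a block is in progress, $b_i\le1$ and no other station succeeds.

**Lemma 3.** *Fix $N$. The following hold uniformly over the initial state of a block.*

*(a) If all other counters are at least $B\ge1$, the block is broken with probability at most $4N^22^{-B}$.*

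*(b) The block is never broken with probability at least some $\gamma_N>0$.*

*(c) Among its first $2t$ slots, the mean number lost for $i$ is $O(\log t)$.*

*Proof.* (a) During the block, the other counters evolve like those of independent stations whose transmissions all collide. Continue that evolution forever, and put $g(n)=\sum_{j\ne i}2^{-b_j(n)}$, which is non-increasing.

A break requires another station to send in some slot $n+1$, which has probability at most $g(n)$. It then requires another such transmission during the geometric time, of mean $2$, that $i$ spends with counter $1$. Its probability is therefore at most
$$2\sum_n\mathbb E g(n)^2\le2N^2\sum_{b\ge B}2^b4^{-b}=4N^22^{-B}.$$

(b) Choose $B$ with $4N^22^{-B}\le1/2$. Let every other station receive a packet in the first slot. Let those with counter below $B$ send exactly in the slots that start with $b_i=0$, while the rest stay silent and $i$ always sends. Within $2B$ slots, either the block is completed or (a) applies. This scenario has probability bounded below.

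(c) Each other station sends $O(\log t)$ times on average in these slots. Each collision is followed on average by at most two slots with $b_i=1$. ∎

If $Q_i=\infty$ and a block is never broken, then all other counters tend to infinity, and $b_i=0$ infinitely often.

**Lemma 4.** *Suppose that initially $Q_i=\infty$ and $b_i<\infty$, and that every other station with a finite counter has a finite queue. Then a.s. station $i$ starts a block that is never broken.*

*Proof.* By Lemma 3(b), it suffices to show that $i$ succeeds infinitely often. The other stations have at most $\lambda n+o(n)$ successes by time $n$. After any slot that is not one of these, (F) shows that they are all silent with probability at least $2^{-N}$.

Suppose that $i$ succeeds finitely often. Its counter then passes through all large values. On first reaching $b$, it stays there for $2^b$ slots with conditional probability at least $1/4$. So there are a.s. infinitely many $b$ such that $b_i(n)\le b$ for all $n\le2^b$. Along these $b$, for each fixed $k$,
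$$\sum_{k\le n<2^b}\sigma_i(n)\ge2^{-N}(1-\lambda-o(1)).$$
Hence $\sum_n\sigma_i(n)=\infty$. By the conditional Borel–Cantelli lemma, the event under consideration has probability zero. ∎

### C. Stationary Regimes

We use the following theorem of Aldous [3]. Suppose that packets arrive in i.i.d. Poisson batches of positive mean, and that each packet is sent independently with probability $2^{-b}$ after $b$ collisions. Then the number of successes in the first $K$ slots is a.s. $o(K)$.

Let $L=\{i:b_i<\infty\}$.

**Proposition 5.** *Every ergodic $\pi\in\Pi$ is of one of two types: a* capture law, *under which $L=\{j\}$, $Q_j=\infty$ and $b_j=0$; or a* regular law, *under which all stations in $L$ have finite queues. Moreover, there are $\varepsilon_N\to0$ and $C=C(\lambda)$ such that, for all $\pi\in\Pi$,*
$$-\varepsilon_NN\le\pi(X\xi)\le\varepsilon_N\,\pi(|L|)+1,\qquad \pi(\mathrm{collision})\le C\,\frac{\log N}{N}\,\pi(|L|).$$

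*Proof.* We may assume that $\pi$ is ergodic. Then $L$ and the set of infinite queues are deterministic.

Suppose $j\in L$ has $Q_j=\infty$. By stationarity it succeeds infinitely often, so one of its blocks is never broken. All other counters then tend to infinity, and by stationarity they are infinite. Thus $\pi$ is a capture law, and the bounds hold. From now on, $\pi$ is regular and $L\neq\emptyset$.

*Collisions.* A station in $L$ succeeds at rate $\lambda/N$, and each packet is sent at most once with each counter value. The station therefore sends with counter $b$ at rate at most $\min(\lambda/N,2^{-b})$. Summing over $b$ gives the collision bound.

*The largest window.* For $i\in L$, the drift of $W_i\wedge2^k$ is $0$ on $\{b_i=0\}$, equals $\mathbb E_n\xi_{n+1}$ on $\{1\le b_i<k\}$, and lies in $[-1,0]$ on $\{b_i\ge k\}$. Its stationary mean is zero. Letting $k\to\infty$ gives $\pi(\xi;b_i\ge1)=0$, and hence
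$$\pi(X\xi)=|L|\,\pi(\xi).$$

Let $b^*=\max_{i\in L}b_i$. By following a maximizing station, we see that the drift of $\max_{i\in L}W_i\wedge2^k$ is at least $\mathbb E_n\xi_{n+1}$ on $\{1\le b^*<k\}$. It is $0$ on $\{b^*=0\}$ and at least $-1$ on $\{b^*\ge k\}$. So $\pi(\xi;b^*\ge1)\le0$. A busy slot with $b^*=0$ contains the first transmission of some packet. Therefore
$$\pi(\xi)\le\min\{\lambda|L|/N,\ \pi(b^*=0)\}.\tag{4}$$

*Calm slots.* Fix $\varepsilon>0$. Call slot $n+1$ *calm* if at least $\varepsilon N$ stations are empty at time $n$, and either $b^*(n)=0$ or the slot is idle. We claim that $\pi(\mathrm{calm})\to0$ as $N\to\infty$, uniformly in $\pi$.

In a period of $K$ slots, wait until $\lceil\varepsilon N\rceil$ stations are empty, and tag the next packet arriving at each of them. Give each tagged packet its own random list of transmission slots, which it follows until it succeeds. By induction on time, a packet present in the system made of tagged packets alone is also present in the real system.

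Over $K$ slots, the tagged system converges in law, as $N\to\infty$, to Aldous's model with rate $\varepsilon\lambda$. In that model, a slot without retransmissions is a success with conditional probability $\varepsilon\lambda e^{-\varepsilon\lambda}$. By Aldous's theorem, the mean number of such slots is $o(K)$. No tagged packet is retransmitted in a calm slot. The claim follows by letting $N\to\infty$ and then $K\to\infty$.

*Conclusion.* If $|L|\le2\varepsilon N$, then (4) gives $\pi(\xi)\le2\varepsilon$. Otherwise, by (F), at least $|L|-1\ge\varepsilon N$ stations are empty when $b^*=0$, so (4) gives $\pi(\xi)\le\pi(\mathrm{calm})$. Finally, all stations with counter $0$ are empty before an idle slot. Hence $\pi(X\xi)\ge-\varepsilon N-N\pi(\mathrm{calm})$. Since $\varepsilon$ is arbitrary, the proof is complete. ∎

Put $L_B(n)=\#\{i:b_i(n)<B\}$. This is a continuous function of the state, and it increases to $|L|$ as $B\to\infty$. Lemma 2 and the martingale strong law now give the following.

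**Corollary 6.** *For each $N$ there is a finite $B=B_N\ge1$ such that, a.s. and uniformly over intervals $I\subset[0,t)$,*
$$-\varepsilon_NN|I|-o(t)\le\sum_{n\in I}X(n)\xi_{n+1}\le\varepsilon_N\sum_{n\in I}L_B(n)+2|I|+o(t),\tag{5}$$
$$\#\{\text{collisions in }I\}\le C\,\frac{\log N}{N}\sum_{n\in I}L_B(n)+\frac{|I|}{N}+o(t).\tag{6}$$

### D. Reduction of the Backlog to Ages

**Lemma 7.** *Fix $N$. With probability tending to one as $t\to\infty$,*
$$\max_{n\le t}\Big|Q(n)-\frac\lambda N\sum_iA_i(n)\Big|\le\frac tN .$$

*Proof.* Put $R_i(n)=Q_i(n-A_i(n))$. Station $i$ has no success in the last $A_i(n)$ slots. By the strong law, uniformly in $n\le t$,
$$Q_i(n)=R_i(n)+\lambda A_i(n)/N+o(t),\qquad R_i(n)\le\lambda t/N+o(t).$$
It therefore suffices to show, for each $\delta\in(0,1)$, that with high probability no two stations have $R_i(n)>\delta t$ at the same time $n\le t$. Fix $\eta>0$, and call a success of $i$ *late* if it is made with $W_i\ge\eta t$.

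*Step 1. With probability tending to one, after each late success up to time $t$, station $i$ loses at most $\delta t/4$ slots before it empties or time $2t$ is reached.*

For an integer $B'$, let
$$\mathcal C=\{b_i=0,\ Q_i\ge1,\ b_j\ge B'\text{ for all }j\ne i\}.$$
For a state $z$ with $b_i\ge1$, force $i$ to send in the next slot. Let $G_K(z)$ be the probability that it succeeds and that the chain then avoids $\mathcal C$ for $K$ slots. The functions $\mathbf 1\{b_i\ge K\}G_K$ are continuous and decrease in $K$.

Their limit vanishes a.s. under every ergodic law. Indeed, suppose $b_i=\infty$. Under a capture law, the forced transmission collides. Under a regular law, stationarity forces $Q_i=\infty$, and Lemma 4 applies after the success.

The mean number of late successes followed by such an avoidance is at most
$$\frac1{\eta t}\sum_{n<t}\mathbb E\big[\mathbf 1\{W_i(n)\ge\eta t\}\,G_K(Z(n))\big].$$
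By Lemma 2, this tends to zero as $t\to\infty$ and then $K\to\infty$. The mean total number of late successes is at most $1/\eta$. Apply Lemma 3(a) and (c) to the blocks started in $\mathcal C$, and let $B'\to\infty$.

*Step 2. With probability $1-O(\eta)-o(1)$, each success at a time $m\le t$ with $Q_i(m)>\delta t$ is late, or follows a late success in the same busy period of $i$.*

At most $2/\delta$ busy periods reach the level $\delta t/2$ by time $t$. Let $\tau$ be the first time at which one of them does so. The rest of that busy period alternates between waits for a success of $i$ and capture blocks. By Lemma 3(b), the mean number of each is at most $1+1/\gamma_N$. On average, a wait contains at most $2\eta t+1$ slots with $W_i<\eta t$, and a block contains $O(\log t)$ lost slots before time $t$.

Suppose that $Q_i(m)>\delta t$ at a success $m$, with no late success in $(\tau,m]$. Then $W_i<\eta t$ throughout the waits in $(\tau,m]$. At least $\delta t/2-1$ slots of this interval are lost, since $Q_i$ cannot grow in a successful slot. Markov's inequality proves Step 2, with a constant depending on $N$ and $\delta$.

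*Conclusion.* If $R_i(n)>\delta t$, then $n-A_i(n)$ is a success time by (F), and $Q_i(n)>\delta t$. On the events of the two steps, $i$ loses at most a quarter of the next $\lceil\delta t\rceil$ slots. This cannot hold for two stations at once. Let $\eta\to0$. ∎

## IV. Throughput

### A. Scaling

Call a power of two $t\ge2^{B_N}N^3$ *admissible* for $N$ if the following hold together with probability at least $1-1/N$:

- the bound of Lemma 7;
- the bounds (5) and (6), with $t/N$ in place of $o(t)$;
- the number of arrivals up to each $n\le t$ is within $t/N$ of $\lambda n$.

All sufficiently large powers of two are admissible. For such a $t$, put $a_i=A_i/t$ and $w_i=W_i/t$. For $s\in[0,1]$, let $\mu^N_s$ be the empirical law of the pairs $(a_i,w_i)$ at time $\lfloor st\rfloor$. It is a probability measure on the compact space $[0,1]\times(\{0,\infty\}\cup2^{\mathbb Z})$. We write $\langle\mu,f\rangle$ for $\int f\,d\mu$.

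### B. Reduction to an Integral Equation

Let $q_j=\prod_{k>j}(1-2^{-k})$ for $j\ge-1$. Then $q_{-1}=0$, $q_j\uparrow1$ and $q_j-q_{j-1}=2^{-j}q_j$. For $v>0$ and $w\in2^{\mathbb Z}$, define
$$\rho_w(v)=\sum_{j\ge0}\frac{q_j}{2^jw}\,e^{-v/(2^jw)},\qquad \rho_0(v)=\sum_{y\in2^{\mathbb Z}}\frac{e^{-v/y}}{y},\qquad\rho_\infty=0.$$
The relation between consecutive $q_j$ gives
$$w\rho_w'=\rho_{2w}-\rho_w,\qquad w\rho_w(0+)=1.\tag{7}$$
Also $\rho_w\uparrow\rho_0$ as $w\downarrow0$. The function $p(v)=v\rho_0(v)$ satisfies $p(2v)=p(v)$, so it is bounded.

**Proposition 8.** *Let $N\to\infty$ along a sequence, with admissible horizons $t=t_N$. Let $\Omega_N$ be events whose probabilities are bounded away from zero. One can choose a subsequence, and a sample path in each $\Omega_N$, such that $\mu^N_s\to\mu_s$ for every $s$, while $S(\lfloor st\rfloor)/t$ and $D(\lfloor st\rfloor)/t$ converge uniformly to Lipschitz functions $\bar S$ and $\bar D$, with the following properties. Put*
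$$c=\bar S',\qquad E=\{c>0\},\qquad\bar a(s)=\langle\mu_s,a\rangle,\qquad H(s)=\lambda\Big\langle\mu_s,\frac aw\mathbf 1\{w>0\}\Big\rangle .$$
*Then $H\in L^2[0,1]$, $\bar D(s)=\lambda(s-\bar a(s))$, and:*

*(i) $0\le c\le1$ a.e., and $\mu_s(0<w<\infty)=1$ for a.e. $s\in E$;*

*(ii) for a.e. $s$,*
$$\bar a(s)=\int_0^sc(u)\,\big\langle\mu_u,(a+s-u)\rho_{2w}(s-u)\big\rangle\,du;\tag{8}$$

*(iii) a.e. on $E$, we have $c=2\bar D'-1$ and $(1-c)H=1+c$.*

By (ii), a backlog of linear size can only originate in periods when the channel is busy more than half of the time. By (iii), collisions are negligible in such periods, so the success rate must exceed $1/2$ there.

### C. Main Throughput Results

**Theorem 1.** *If $0<\lambda\le1/2$, then*
$$\lim_{N\to\infty}\ \limsup_{t\to\infty}\ \frac{\mathbb E\big[Q(t)+|S(t)|\big]}{t}=0 .$$
*In particular, $\theta_N(\lambda)\to\lambda$. In the same iterated limit, the fractions of idle, successful and collision slots converge in mean to $1/2$, $\lambda$ and $1/2-\lambda$.*

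**Theorem 2.** *If $1/2<\lambda<1$, then*
$$\liminf_{N\to\infty}\ \liminf_{t\to\infty}\ \frac{\mathbb EQ(t)}{t}>0 .$$
*In particular, $\limsup_N\theta_N(\lambda)<\lambda$.*

Proposition 8 and both theorems are proved in the appendix.

## V. Discussion and Open Questions

### A. On the Scope of the Results

Theorem 1 says that the fraction of the traffic left undelivered in the long run vanishes as $N$ grows. It does not say that this fraction is zero for fixed $N$, and it gives no bound on the mean delay. The compactness arguments also give no estimate of the time needed to reach the long-run regime.

### B. Open Problems

1. Is the chain positive recurrent for some fixed $\lambda>0$ and all large $N$?
2. What is the limiting throughput for $\lambda>1/2$?
3. Is the threshold $1/r$ when the sending probability is $r^{-b}$? Lemma 9 below uses the small size of a periodic term, and that size depends on the base.

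## Appendix

### A. Proof of Proposition 8

Every error written $o(1)$ below tends to zero in probability, and only countably many estimates are needed. By a diagonal choice, we select paths in $\Omega_N$ along which all of them hold. By (2), we may also require that
$$\int_0^1\Big\langle\mu^N_s,\ w+\Big(\frac{a+1/t}{w}\Big)^2\Big\rangle ds$$
stays bounded, and likewise the average over $i$ of the total variation of $w_i$.

#### 1) Compactness

Each $a_i$ has total variation at most $2$. Helly's theorem, applied to a countable dense family of Lipschitz test functions, gives a subsequence along which $\mu^N_s\to\mu_s$ for all $s$. The Arzelà–Ascoli theorem gives $\bar S$ and $\bar D$.

By Fatou's lemma, $H\in L^2$, and for a.e. $s$ the measure $\mu_s$ gives no mass to $\{w=\infty\}$ or to $\{w=0,\ a>0\}$. Lemma 7 gives $\bar D=\lambda(s-\bar a)$.

#### 2) Two identities

Let $J\subset[0,t)$ be an interval of $T\ge tN^{-1/4}$ time points. Call a station *active* from the first time $n\in J$ at which $b_i(n)<B_N$. Let $\nu(J)$ be the number of stations that become active. Write $x_i=W_i/T$, and let $\varphi$ be a fixed bounded function that is constant on some interval $(0,\kappa]$. Summing (1) gives, at the end of $J$,
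$$\sum_{i\text{ active}}x_i\varphi(x_i)=\frac1T\sum_{n\in J}\Big[\sum_{i\text{ active}}\big((1+\xi_{n+1})\varphi(2x_i)-\varphi(x_i)\big)-\varphi(\kappa)X(n)\xi_{n+1}\Big]+\mathcal E,\tag{9}$$
with $\mathbb E\mathcal E^2=O(N)$.

Here the term in $X$ corrects for the stations with counter $0$. The terms in $\sigma_i$ and the values at activation contribute $O(1)$. The martingale part is bounded by (3), since $\mathbb E[W_i;\ i\text{ active}]\le2^{B_N}+T$. Replacing $\mathbb E_n\xi_{n+1}$ by $\xi_{n+1}$ adds a martingale of variance $O(N^2/T)$.

For the second identity, consider the test functions
$$\varphi=\min(1,v/w),\quad v\in2^{\mathbb Z},\qquad\text{and}\qquad\varphi=(a+r-s)\rho_w(r-s),\quad r\in\mathbb Q,\ s<r.$$
Put $\mathcal A\varphi=w(\partial_s+\partial_a)\varphi+\varphi(s,a,2w)-\varphi(s,a,w)$. By (7), $\mathcal A\varphi=0$ for the second family.

Apply (1) to $w_i\varphi(n/t,a_i,w_i)$, add the deterministic motion of $(s,a)$, and average over all stations. The discretization errors and the terms in $\sigma_i$, which now include the reset of the age, are $o(1)$. The martingale part has variance $O(1/N)$ by (3). The correction for stations with counter $0$ is
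$$\frac1{Nt}\sum_{n<st}\varphi(n/t,0,4/t)\,X(n)\xi_{n+1}.$$
It tends to zero by (5) and summation by parts. In the limit,
$$\langle\mu_s,w\varphi\rangle=\int_0^s\big\langle\mu_u,\ \mathcal A\varphi+c(u)\varphi(u,a,2w)\big\rangle\,du.\tag{10}$$
The product passes to the limit because $\langle\mu^N_u,\varphi(u,a,2w)\rangle$ converges pointwise and boundedly, while $\xi_{\lfloor ut\rfloor+1}$ converges weakly to $c$.

#### 3) Proof of (i) and (ii)

Suppose that $\bar S$ is not non-decreasing. Then there are a dyadic rational $r$ and a time $s>r$ such that $\bar S(u)>\bar S(s)$ for all $u\in[r,s)$.

Count active stations from time $rt$. Let $\alpha(u)$ be the limiting fraction that is active at time $ut$. This function is non-decreasing, and it exists along a further subsequence. Identity (9) with $\varphi=1$ and the lower bound in (5) give $\int_r^s\alpha\,d\bar S\ge0$, first for dyadic endpoints and then by continuity.

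Write $\alpha$ on $[r,s)$ as a mixture of indicators of intervals ending at $s$. Each such interval of positive length contributes a strictly negative amount. Hence $\alpha=0$ on $[r,s)$.

On the other hand, by Lemma 1, an inactive station with $w_i\le K$ succeeds, and so becomes active, with conditional probability at least $\mathbb P_n(\mathrm{idle})/(Kt)$. The number of these activations differs from its compensator by a martingale of variance at most $N$. Thus, for $u<s$,
$$\alpha(u)\ge\frac1K\int_r^u\big(\mu_v(w\le K)-\alpha(v)\big)\frac{1-c(v)}2\,dv .$$
Since $\alpha=0$ and $K$ is arbitrary, $c=1$ a.e. on $[r,s]$. This is a contradiction, so $c\ge0$.

Next, take $\varphi=\min(1,v/w)$ in (10) and let $v\to0$. This gives $\int_0^sc(u)\mu_u(w=0)\,du=0$, which completes (i).

Finally, take the second family in (10) and let $r\downarrow s$. By (7), the left side tends to $\langle\mu_s,a\mathbf 1\{w>0\}\rangle$, which equals $\bar a(s)$ for a.e. $s$. On the right, use monotone convergence for $a\rho_{2w}(r-u)$ and bounded convergence for $(r-u)\rho_{2w}(r-u)$. This proves (ii).

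#### 4) Busy intervals contain few collisions

Fix $\eta\in(0,1)$ and an integer $K$, to be chosen. A dyadic interval of depth $d$ has length $t2^{-d}$. Call it *heavy* if the average of $\xi$ is at least $\eta$ on each of its $2^K$ dyadic subintervals $J'$ of depth $d+K$.

*Claim. For a suitable $K=K(\eta)$, with probability tending to one, every heavy $J$ of depth at most $\frac14\log_2N$ satisfies*
$$2^{-K}\sum_{J'}\nu(J')\le\tfrac12\nu(J)+N^{0.9}.\tag{11}$$

Choose $\vartheta\in(0,1)$ with $2^\vartheta\le1+\eta/2$, and then $\kappa$ with $\kappa^\vartheta\le\eta/32$. Let $\varphi(x)=\max(x,\kappa)^{-\vartheta}$, and put
$$\phi_i(n)=\mathbf 1\{i\text{ active}\}\,\varphi(2x_i(n)),\qquad\Phi=\sum_i\phi_i .$$
Let $\bar\Phi$ be the average of $\Phi$ over $J$. Let $V$ be the sum of the total variations of the $\phi_i$ on $J$.

After activation, $\phi_i$ changes with probability at most $4/(\kappa T)$ per slot, and by at most $\kappa^{-\vartheta}$. So $V\le C_\kappa\nu(J)$, up to a martingale of variance $O(N)$. There are at most $2N^{1/4}$ intervals $J$. By Chebyshev's inequality, we may assume that these martingales and the errors in (9) are all at most $N^{0.8}$.

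We estimate the terms of (9) as follows.

- The left side is at most $\sum_{\text{active}}(1+x_i)\le2\nu(J)+N^{0.8}$, by (9) with $\varphi=1$.
- We have $(1+\xi)\varphi(2x)-\varphi(x)\ge(\xi-\eta/2)\varphi(2x)$.
- Since $\Phi\ge\kappa^{-\vartheta}L_{B_N}$, (5) gives $\varphi(\kappa)T^{-1}\sum_JX\xi\le\varepsilon_N\bar\Phi+O(1)$.
- Since $J$ is heavy, $T^{-1}\sum_J\Phi\xi\ge\eta\bar\Phi-2^{1-K}V$.

Once $\varepsilon_N\le\eta/4$, these bounds give
$$\tfrac\eta4\bar\Phi\le2\nu(J)+2^{1-K}V+O(N^{0.8}).$$
Each station counted in $\nu(J')$ has $\phi_i=\kappa^{-\vartheta}$ at some time in $J'$. Therefore
$$2^{-K}\sum_{J'}\nu(J')\le\kappa^\vartheta(\bar\Phi+2^{-K}V)\le\big(\tfrac14+O(2^{-K})\big)\nu(J)+O(N^{0.8}).$$
A large $K$ proves the claim.

Now let $c_d(s)$ be the average of $\xi$ over the interval of depth $d$ containing $st$. Under Lebesgue measure on $[0,1]$, this is a martingale in $d$ bounded by $1$. Put $m=\lfloor\sqrt{\log_2N}\rfloor$. By orthogonality of increments, there is a depth $\ell=\ell_N$ with
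$$\tfrac18\log_2N\le\ell\le\tfrac14\log_2N-m,\qquad\|c_{\ell+m}-c_\ell\|_2^2=O(1/m).$$

Let $G$ be the set of points whose intervals of depths $\ell+jK$, for $0\le j<\lfloor m/K\rfloor$, are all heavy. Inside $\{c_\ell\ge2\eta\}$, a maximal non-heavy interval at these depths has a subinterval of relative length $2^{-K}$ on which $\max_{\ell\le d\le\ell+m}|c_d-c_\ell|>\eta$. By Doob's inequality, the set $\{c_\ell\ge2\eta\}\setminus G$ has measure $O(2^K/(m\eta^2))$, which tends to zero.

Iterate (11) on $G$, and apply (6) to the intervals of the last generation. The number of collisions in $G$, divided by $t$, is at most
$$C\,\frac{\log N}N\big(N2^{-\lfloor m/K\rfloor}+2N^{0.9}\big)+o(1)=o(1).$$

Let $h_N,d_N,k_N$ be the fractions of idle, successful and collision slots in the interval of depth $\ell$ containing $st$. Then $c_\ell=1-2h_N$. Since $\eta$ is arbitrary, we have proved
$$k_N\,(1-2h_N)^+\to0\quad\text{in }L^1[0,1].\tag{12}$$

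#### 5) Proof of (iii)

If $b_i\ge1$, then $\Delta A_i=1-(A_i+1)\mathbf 1\{i\text{ succeeds}\}$. If $b_i=0$, then $\Delta A_i$ is the indicator of a packet's first collision, and there are at most $2t$ of these in all. Lemma 7 therefore gives, for $n\le t$,
$$D(n)=\frac\lambda N\sum_{k<n}\Big[X(k)+\sum_{i:\,b_i(k)\ge1}(A_i(k)+1)\mathbf 1\{i\text{ succeeds in slot }k+1\}\Big]+O(t/N).$$
The terms $A_i+1$ at successes are each at most $t$, and their sum is at most $Nt$. So their compensated sum has variance at most $Nt^2$. Define, at time $\lfloor st\rfloor$,
$$Y_N(s)=\frac\lambda N\sum_{i:\,b_i\ge1}\frac{A_i+1}{W_i-1},\qquad U_N(s)=Y_N(s)\,\mathbf 1_{\mathrm{idle}}+\frac{\lambda X}N ,$$
where $\mathbf 1_{\mathrm{idle}}$ refers to the next slot. Lemma 1 and Doob's inequality give, with probability tending to one and uniformly in $s$,
$$D(\lfloor st\rfloor)/t=\int_0^sU_N(u)\,du+O(N^{-1/3}).\tag{13}$$

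The functions $Y_N$ are bounded in $L^2$. By Cauchy–Schwarz, the stations with $w_i\le v$ contribute at most a constant times $\big(\int_E\mu^N_s(w\le v)\,ds\big)^{1/2}$ to $\int_EY_N$. By (i), this vanishes as $N\to\infty$ and then $v\to0$. Hence $Y_N\to H$ and $X/N\to0$ in $L^1(E)$.

Averaging over intervals of depth $\ell$ is a self-adjoint contraction that converges strongly to the identity in $L^1$ and $L^2$. The intervals have relative length at least $N^{-1/4}$, so the error in (13) is negligible after averaging. It follows that $d_N-Hh_N\to0$ in $L^1(E)$. Since $h_N+d_N+k_N=1$,
$$1-2h_N=(H-1)h_N+k_N+o(1)\quad\text{in }L^1(E).$$

On $E\cap\{H\le1\}$, this gives $(1-2h_N)^+\le k_N+o(1)$, so (12) forces $(1-2h_N)^+\to0$. As $1-2h_N$ converges weakly to $c>0$, this set is null. On $E\cap\{H>1\}$, we get $k_N\le(1-2h_N)^++o(1)$, so (12) forces $k_N\to0$. Taking weak limits on $E$ gives
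$$\frac{1+c}2=\bar D'=H\,\frac{1-c}2 ,$$
which is (iii). ∎

### B. A Singular Integral

For $\psi\ge0$ on $\mathbb R$, define
$$M\psi(u)=\sup_{r>0}\frac1r\int_0^r\psi(u+v)\,dv,\qquad T_z\psi(u)=\int_z^\infty p'(v)\psi(u+v)\,dv,\qquad T^*\psi=\sup_{z\in2^{\mathbb Z}}|T_z\psi| .$$

We use two classical facts. The one-sided Hardy–Littlewood inequality states that $\|M\psi\|_r\le\frac r{r-1}\|\psi\|_r$ for $r>1$. The Marcinkiewicz theorem [15, Theorem 1.3.2] implies that an operator with weak $(1,1)$ norm $A_1$ and $L^2$ norm $A_2$ has $L^{3/2}$ norm at most $2\cdot6^{2/3}A_1^{1/3}A_2^{2/3}$.

The next proof is the standard argument of Calderón–Zygmund and Cotlar [15], with the constants tracked.

**Lemma 9.** $\|T^*\psi\|_3\le0.034\,\|\psi\|_3$.

*Proof.* Put $\chi_k=2\pi k/\ln2$. Poisson summation gives
$$p(v)=\frac1{\ln2}\sum_{k\in\mathbb Z}\Gamma(1-i\chi_k)\,v^{i\chi_k},\qquad|\Gamma(1-i\chi)|^2=\frac{\pi\chi}{\sinh\pi\chi}.$$
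Here $|\Gamma(1-i\chi_1)|<4.95\cdot10^{-6}$, and each further modulus is less than $10^{-6}$ times the preceding one. With $\beta=1.3\cdot10^{-4}$, we obtain
$$|p'(v)|\le\beta/v,\qquad|p''(v)|\le10\beta/v^2,\qquad\int_z^{2z}p'=0 .$$

*The $L^2$ bound.* For $\omega\ne0$, choose $y\in2^{\mathbb Z}$ with $2.3\le|\omega|y<4.6$. In $\int_z^\infty p'(v)e^{i\omega v}dv$, the part below $y$ is at most $\beta|\omega|y$ in modulus, by cancellation. The rest is at most $11\beta/(|\omega|y)$, by integration by parts. Hence $\|T_z\|_{2\to2}\le8\beta$.

*The $L^3$ bound.* The adjoint of $T_z$ is convolution with $g=p'\mathbf 1_{(z,\infty)}$. The variation of $g$ on $(r,\infty)$ is at most $11\beta/r$. Thus $\int_{|v|>2r}|g(v-y)-g(v)|\,dv\le11\beta$ for $|y|\le r$.

To bound the measure of $\{|g*f|>x\}$, take the Calderón–Zygmund decomposition of $f$ at height $x/(16\beta)$. In units of $\|f\|_1/x$, the good part contributes at most $32\beta$, the doubled intervals $32\beta$, and the bad part $44\beta$. So the weak $(1,1)$ norm is at most $108\beta$. Interpolation and duality give $\|T_z\|_{3\to3}\le126\beta$.

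*The supremum.* Fix $z_0\in2^{\mathbb Z}$, write $T=T_{z_0}$, and let $z\ge2z_0$. Put $\psi_1=\psi\mathbf 1_{(u,u+z)}$ and $\psi_2=\psi\mathbf 1_{[u+z,\infty)}$. For $x\in(u,u+z/2)$, we have $T\psi_2(x)=T\psi(x)-T\psi_1(x)$, and
$$|T_z\psi(u)-T\psi_2(x)|\le\int_z^\infty\frac{5\beta z}{(v-z/2)^2}\,\psi(u+v)\,dv\le30\beta\,M\psi(u).$$
Average over $x$, and use the $L^2$ bound for $T\psi_1$. This gives
$$|T_z\psi|\le30\beta\,M\psi+M|T\psi|+12\beta\,\big(M(\psi^2)\big)^{1/2}.$$
The right side does not depend on $z$. Its $L^3$ norm is at most $(45+189+21)\beta\|\psi\|_3\le0.034\|\psi\|_3$. Let $z_0\to0$. ∎

### C. Proof of Theorem 1

Suppose that the theorem fails. The variables $(Q(t)+|S(t)|)/t$ have uniformly bounded second moments. So there are $\delta>0$, a sequence $N\to\infty$ and admissible horizons for which the events
$$\Omega_N=\Big\{\max_{n\le t}\big(Q(n)+|S(n)|\big)\ge\delta t\Big\}$$
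have probability at least $\delta$. Apply Proposition 8. It suffices to prove that $c=0$ a.e. Indeed, (8) then gives $\bar a=0$, so $\bar S=0$ and $\bar D(s)=\lambda s$, contradicting the choice of $\Omega_N$.

Let $\psi$ be smooth, with values in $[0,1]$ and compact support in $(0,1)$. By (8) and Fubini's theorem,
$$\int\psi\,\bar a'=-\int c(u)\Big\langle\mu_u,\int_0^\infty\psi'(u+v)\,(a+v)\rho_{2w}(v)\,dv\Big\rangle du .$$
By (i), only $0<w<\infty$ contributes. We treat the terms in $a$ and in $v$ separately.

The function $-2w\rho_{2w}'$ is a decreasing probability density on $(0,\infty)$. Integration by parts therefore gives
$$-\int_0^\infty\psi'(u+v)\,a\rho_{2w}(v)\,dv\ge-\frac a{2w}\big(M\psi(u)-\psi(u)\big).$$

Next, $\rho_{2w}$ is a convex combination, with weights $q_j-q_{j-1}$, of the functions
$$e_z(v)=\sum_{y\in2^{\mathbb Z},\ y\ge z}\frac{e^{-v/y}}y .$$
The term of index $y$ in $(ve_z)'$ has the sign of $y-v$. If $v\le z$, all terms are non-negative. If $v>z$, all terms of $p'$ omitted from $(ve_z)'$ are negative. Hence $(ve_z)'\ge p'\mathbf 1_{(z,\infty)}$, and
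$$-\int_0^\infty\psi'(u+v)\,v\rho_{2w}(v)\,dv\ge-T^*\psi(u).$$

Since $2\lambda\le1$, these two bounds yield
$$2\lambda\int\psi\,\bar a'\ge-\int cH\,(M\psi-\psi)-\int c\,T^*\psi .\tag{14}$$
As $\bar a'$ is bounded and $H\in L^2$, approximation in $L^3$ extends (14) to every measurable $\psi$ with values in $[0,1]$ and support in $[0,1]$.

Take $\psi=\min(1,5c)^{1/2}$, which vanishes outside $E$. By (iii), $c+2\lambda\bar a'=2\lambda-1\le0$ on $E$. So (14) gives
$$\int c\,\psi\le\int cH\,(M\psi-\psi)+\int c\,T^*\psi .$$

We have $\psi^2/5\le c\le\psi^2$ and $\psi\le M\psi\le1$ a.e. Where $c\ge1/5$, we have $\psi=1$, so $M\psi-\psi=0$. Where $0<c<1/5$, (iii) gives $H\le3/2$, so $cH\le\frac3{10}\psi^2$. Hölder's inequality and Lemma 9 now give
$$\frac15\|\psi\|_3^3\le\frac3{10}\int\psi^2(M\psi-\psi)+\int\psi^2\,T^*\psi\le(0.15+0.034)\,\|\psi\|_3^3 .$$
Hence $\psi=0$, and so $c=0$ a.e. ∎

### D. Proof of Theorem 2

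Put $\zeta=(2\lambda-1)/8$ and $t'=t+\lfloor\zeta t/2\rfloor$. If $\mathbb EQ(t)>\zeta t$, then $\mathbb EQ(t')\ge\zeta t/2$.

Otherwise, $\mathbb ES(t)\ge2\,\mathbb ED(t)-t\ge6\zeta t$. By Lemma 1, symmetry and (5), for $N$ and then $t$ large enough,
$$\mathbb EW_1(t)=2+\mathbb ES(t)-\frac1N\,\mathbb E\sum_{n<t}X(n)\xi_{n+1}\ge5\zeta t .$$
Since $\mathbb EW_1(t)^2\le3t^2$, Cauchy–Schwarz gives $\mathbb P(W_1(t)\ge4\zeta t)\ge\zeta^2/3$.

On that event, station $1$ stays silent until time $t'$ with probability at least $7/8$, independently of its new arrivals. Summing over stations gives $\mathbb EQ(t')\ge\zeta^3t/16$ for large $t$.

Every large integer is within distance one of some $t'$. Hence $\liminf_t\mathbb EQ(t)/t\ge\zeta^3/20$ for all large $N$. ∎

## References

[1] R. M. Metcalfe and D. R. Boggs, "Ethernet: Distributed packet switching for local computer networks," *Commun. ACM*, vol. 19, pp. 395–404, 1976.

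[2] F. P. Kelly, "Stochastic models of computer communication systems," *J. Roy. Statist. Soc. B*, vol. 47, pp. 379–395, 1985.

[3] D. J. Aldous, "Ultimate instability of exponential back-off protocol for acknowledgment-based transmission control of random access communication channels," *IEEE Trans. Inf. Theory*, vol. 33, pp. 219–223, 1987.

[4] L. A. Goldberg and J. Lapinskas, "The instability of all backoff protocols," arXiv:2602.21315, 2026.

[5] G. Bianchi, "Performance analysis of the IEEE 802.11 distributed coordination function," *IEEE J. Sel. Areas Commun.*, vol. 18, pp. 535–547, 2000.

[6] B.-J. Kwak, N.-O. Song, and L. E. Miller, "Performance analysis of exponential backoff," *IEEE/ACM Trans. Netw.*, vol. 13, pp. 343–355, 2005.

[7] R. Combes, F. Mathieu, and T. Bonald, "Exponential backoff: Meta-stability and implicit admission control," arXiv:2609.37073, 2026.

[8] J. Goodman, A. G. Greenberg, N. Madras, and P. March, "Stability of binary exponential backoff," *J. ACM*, vol. 35, pp. 579–602, 1988.

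[9] H. Al-Ammal, L. A. Goldberg, and P. MacKenzie, "An improved stability bound for binary exponential backoff," *Theory Comput. Syst.*, vol. 34, pp. 229–244, 2001.

[10] J. Håstad, T. Leighton, and B. Rogoff, "Analysis of backoff protocols for multiple access channels," *SIAM J. Comput.*, vol. 25, pp. 740–774, 1996.

[11] S. Shenker, "Some conjectures on the behavior of acknowledgement-based transmission control of random access communication channels," in *Proc. ACM SIGMETRICS*, 1987.

[12] K. K. Ramakrishnan and H. Yang, "The Ethernet capture effect: Analysis and solution," in *Proc. 19th Conf. Local Computer Networks*, 1994.

[13] G. Fayolle, V. A. Malyshev, and M. V. Menshikov, *Topics in the Constructive Theory of Countable Markov Chains*. Cambridge University Press, 1995.

[14] P. Flajolet, "Approximate counting: A detailed analysis," *BIT*, vol. 25, pp. 113–134, 1985.

[15] L. Grafakos, *Classical Fourier Analysis*, 3rd ed. Springer, 2014.
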